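\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sn}{\mathbb{S}^{n-1}}
\newcommand{\HH}{\mathcal{H}^{n-1}}
\newcommand{\di}{\,\mathrm{d}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\dist}{dist}
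\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\ch}{ch}

\title[Strong compactness in $GBD$]{A piecewise Korn--Poincar\'e inequality and strong compactness in $GBD$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, in every dimension, a bounded sequence in $GBD$ becomes bounded in $BD\cap L^\infty$ after subtracting piecewise infinitesimal rigid motions. Up to an arbitrarily small area, their interfaces lie in the set where the sequence has large jumps. This strengthens the compactness theorems of Almi--Tasso and Chambolle--Crismale. The underlying inequality also shows that $GBD$ functions are approximately differentiable a.e., and that $\HH$-a.e.\ point is a Lebesgue point or a jump point of a $BD$ function.
\end{abstract}

\maketitle

\section{Introduction}

The aim of this paper is to replace the pointwise compactness known in $GBD$ by a priori bounds in $BD\cap L^\infty$. Throughout, $n\ge2$. The notation is explained in Section~\ref{s:prelim}.

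\begin{theorem}\label{t:comp}
Let $U\subset\R^n$ be bounded and open, and let $u_k\in GBD(U)$ satisfy $\sup_k\hat\mu_{u_k}(U)<\infty$. Let $V\subseteq U$ be open with $\HH(\partial V)<\infty$, and let $\varepsilon>0$, $\sigma\ge1$. Then there are Caccioppoli partitions $\cP_k$ and piecewise rigid motions $a_k$ subordinate to them such that
\begin{gather}
\sup_k\Big(\|u_k-a_k\|_{L^\infty(V)}+|\E(u_k-a_k)|(V)+\HH(\partial^*\cP_k)\Big)<\infty,\label{e:bounds}\\
\HH\big((V\cap\partial^*\cP_k)\setminus J^\sigma_{u_k}\big)\le\varepsilon\qquad\text{for every }k.\label{e:sharp}
\end{gather}
In particular, a subsequence of $u_k-a_k$ converges weakly$^*$ in $BD(V)$ and strongly in $L^q(V;\R^n)$ for every $q<\infty$.
\end{theorem}

One may take $V=U$ if $U$ is Lipschitz, and the admissible sets $V$ exhaust any $U$. The condition on $\partial V$ cannot be omitted, $\varepsilon=0$ is not allowed, and the partitions must depend on $k$ (Remark~\ref{r:optimal}).

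Under the same assumption on $u_k$, Almi and Tasso~\cite{AT}, extending the $GSBD$ result of~\cite{CC1}, found a subsequence converging a.e.\ outside the set $A=\{|u_k|\to\infty\}$, and estimated the perimeter of $A$. Chambolle and Crismale~\cite{CC2} then obtained a.e.\ convergence in all of $U$ after subtracting rigid motions on the elements of a fixed partition $\mathcal Q$, with
\begin{equation}\label{e:CC}
\HH(U\cap\partial^*\mathcal Q)\le\lim_{\sigma\to\infty}\liminf_{k\to\infty}\HH(J^\sigma_{u_k}).
\end{equation}
Neither theorem gives a bound in a Lebesgue space or in $BD$. Both convergence statements, and~\eqref{e:CC}, follow from Theorem~\ref{t:comp} (Remark~\ref{r:recover}).

Theorem~\ref{t:comp} comes from an inequality for a single function.

\begin{theorem}\label{t:korn}
Let $V\subset\R^n$ be bounded and open, let $u\in GBD(V)$, and assume $\hat\mu_u(V)+\HH(\partial V)\le M<\infty$. For $\varepsilon\in(0,1]$ and $\sigma\ge1$ there are a Caccioppoli partition $\cP$ and a piecewise rigid motion $a$ subordinate to it such that
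\begin{gather*}
\|u-a\|_{L^\infty(V)}\le C_{n,\varepsilon,\sigma},\qquad |\E(u-a)|(V)\le C_{n,\varepsilon,\sigma}M,\\
\HH(\partial^*\cP)\le C_nM,\qquad \HH\big((V\cap\partial^*\cP)\setminus J_u^\sigma\big)\le\varepsilon M.
\end{gather*}
\end{theorem}

For the full gradient, statements of this kind follow from the coarea formula. For the symmetric gradient, the closest results are Friedrich's piecewise Korn inequality~\cite{F} and its sharp form by Friedrich and Solombrino~\cite{FS}. They require $n=2$, $u\in GSBD$, $e(u)\in L^2$ and a jump set of finite length. They also estimate the full gradient, which we do not do. The inequalities of~\cite{CCF,CCS,CC2} hold in every dimension, but they discard an exceptional set, which may be the whole domain unless the jump set is small.

Theorem~\ref{t:korn} and its proof have further consequences.

\begin{corollary}\label{c:fine}
Let $U\subset\R^n$ be bounded and open, and let $u\in GBD(U)$.
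\begin{enumerate}[\rm(a)]
\item If $\HH(\partial U)<\infty$, then for every $\delta>0$ we can write $u=v+a$, where $v\in BD(U)$, $\|v\|_\infty\le\delta$, and $a$ is a piecewise rigid motion.
\item The function $u$ is approximately differentiable a.e.\ in $U$.
\item It has a finite approximate limit at $\HH$-a.e.\ point of $U\setminus J_u$. If $u\in BD(U)$, then $\HH$-a.e.\ point of $U\setminus J_u$ is a Lebesgue point.
\end{enumerate}
Moreover, if $\mu$ is a positive Radon measure with $\mu(B_r(x))\le r^{n-1}$ for all balls, then
\begin{equation}\label{e:trace}
\int_{\R^n}|v|\di\mu\le C_n\int_{\R^n}|e(v)|\di x\qquad\text{for all }v\in C^1_c(\R^n;\R^n).
\end{equation}
\end{corollary}

Property (b) was known in $GSBD^p$ for $p>1$~\cite{F,CCS}, and is recorded as open for $GBD$ in~\cite{DD}. The $BD$ statement in (c) answers a question going back to~\cite{ACD}. Inequality~\eqref{e:trace} is, for the symmetric gradient, the codimension one endpoint of the trace inequalities of~\cite{GRV}. To our knowledge these last two statements were also open.

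The proof uses the defect in the triangle inequality for the truncated increments of the slices of $u$. This defect is summable over all locations and scales, like the non-monotonicity of Cheeger, Kleiner and Naor~\cite{CKN}. We run a stopping time argument for local oscillations, in the spirit of Lerner~\cite{L}. The main point, Lemma~\ref{l:step}, is that the defect controls the perimeters of the stopping cubes, weighted by their oscillations. Two further ideas are borrowed: the choice of a simplex in Lemma~\ref{l:korn} is that of~\cite{CCF}, and the final merging of pieces uses a shifting device as in~\cite{B}.

\section{Preliminaries and notation}\label{s:prelim}

The letters $c,C$ denote positive constants depending only on $n$. We write $|E|$, $\Per(E)$, $\partial^*E$ and $\chi_E$ for the Lebesgue measure, the perimeter in $\R^n$, the reduced boundary and the characteristic function of $E$. The normalized surface measure on $\Sn$ is $\omega$, and $\pi_\xi$ is the projection onto $\xi^\perp$. Dyadic cubes are half-open. A cube $Q$ has side $\ell(Q)$ and concentric dilates $\lambda Q$, and $Q^*:=11Q$. Note that $Q\subseteq P$ implies $\lambda Q\subseteq\lambda P$ for $\lambda\ge1$.

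A \emph{rigid motion} is an affine map $g\colon\R^n\to\R^n$ with skew-symmetric gradient. Thus $g\cdot\xi$ is constant on lines of direction $\xi$. We use three elementary facts.
\begin{enumerate}
\item[(F1)] If $b$ is affine, $F\subseteq Q$ and $|F|\ge\alpha|Q|>0$, then $\sup_Q|b|\le C_{n,\alpha}\sup_F|b|$.
\item[(F2)] If $b$ is a nonconstant rigid motion, there is an affine subspace $Z_b$ of dimension $n-2$ such that $|b(x)|\ge\|\nabla b\|\dist(x,Z_b)$. To see this, project $b$ onto an invariant $2$-plane on which $\nabla b$ attains its operator norm.
\item[(F3)] For $v\in\R^n$ and $\beta>0$ we have $\omega(\{\xi:|v\cdot\xi|<\beta|v|\})\le C\beta$.
\end{enumerate}

A \emph{Caccioppoli partition} is a countable partition $\cP$ of $\R^n$, up to null sets, with $\sum_{E\in\cP}\Per(E)<\infty$. We set $\partial^*\cP:=\bigcup_{E\in\cP}\partial^*E$. By~\cite[Theorem~4.17]{AFP}, $\HH$-a.e.\ point either has density one for some element or lies in the reduced boundary of exactly two elements. The common refinement of two Caccioppoli partitions is again one. A \emph{piecewise rigid motion} subordinate to $\cP$ is a function that agrees with a rigid motion on each element.

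Let $\cF$ be a family of cubes of one dyadic grid with $\sum_{R\in\cF}\ell(R)^{n-1}<\infty$. Its \emph{cells} are
\[
D_R:=R\setminus\bigcup\{R'\in\cF:R'\subsetneq R\}\quad(R\in\cF),\qquad D_\infty:=\R^n\setminus\bigcup_{R\in\cF}R.
\]
Almost every point lies in finitely many cubes of $\cF$. Hence the cells form a Caccioppoli partition, of total perimeter at most $4n\sum_{R\in\cF}\ell(R)^{n-1}$.

For a measurable $u$, the approximate jump set is $J_u$, the jump is $[u]=u^+-u^-$, and $J^\sigma_u:=\{x\in J_u:|[u](x)|\ge\sigma\}$. For $\xi\in\Sn$ and $y\in\xi^\perp$ put $B^\xi_y:=\{t:y+t\xi\in B\}$ and $\hat u^\xi_y(t):=u(y+t\xi)\cdot\xi$. Following~\cite{DM}, $u\in GBD(U)$ if there is a finite measure $\lambda$ on $U$ such that, for every $\xi$, almost all slices $\hat u_y^\xi$ are in $BV_{\rm loc}(U^\xi_y)$ and
\[
\int_{\xi^\perp}\Big(|D\hat u^\xi_y|\big(B^\xi_y\setminus J^1_{\hat u^\xi_y}\big)+\mathcal H^0\big(B^\xi_y\cap J^1_{\hat u^\xi_y}\big)\Big)\di\HH(y)\le\lambda(B)
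\]
for all Borel sets $B\subseteq U$. The least such $\lambda$ is $\hat\mu_u$. The space $GSBD(U)$ is obtained by requiring the slices to be in $SBV_{\rm loc}$.

Finally, $BD$ consists of the $L^1$ functions $v$ whose symmetrized derivative $\E v$ is a finite measure. We use the following facts from~\cite{T,ACD}. On a ball $B$, the space $BD(B)$ embeds compactly in $L^1$, and $\|v-g\|_{L^{n/(n-1)}(B)}\le C|\E v|(B)$ for some rigid motion $g$. Functions in $BD$ are approximately differentiable a.e., and have one-sided approximate limits $\HH$-a.e.\ on every countably $\HH$-rectifiable set.

\section{Proof of Theorems~\ref{t:comp} and~\ref{t:korn}}

In the lemmas of this section, $u\colon\R^n\to\R^n$ is a Borel function with bounded support. Two definitions come first.

\begin{definition}
Set $d(x,x):=0$ and, for $x\ne y$,
\[
d(x,y):=\min\Big\{1,\frac{|(u(x)-u(y))\cdot(x-y)|}{|x-y|}\Big\}.
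\]
This quantity does not change if a rigid motion is subtracted from $u$. For collinear points $z,x,z'$ the \emph{defect}
\[
\Delta(z,x,z'):=d(z,x)+d(x,z')-d(z,z')
\]
is nonnegative. An oriented segment $I=[z,z+h]$ has length $|I|=|h|$ and direction $h/|h|$. We put $d(I):=d(z,z+h)$ and $\Delta(I):=\Delta(z,z+h/2,z+h)$. We write $J\preceq I$ if $J$ is obtained from $I$ by finitely many bisections, possibly none. On the set of segments we use the measure $\mathrm d\nu:=|h|^{-n-1}\di z\di h$, and we let $\cI_r:=\{I:r\le|I|<2r\}$.
\end{definition}

\begin{definition}
Fix $\kappa=\kappa(n)\in(0,1/4]$ so small that $\kappa_1:=12^n\kappa$ satisfies
\begin{equation}\label{e:kappa}
8\kappa_1\le|B_2\setminus B_1|,\qquad 2^{n+2}(13\sqrt n)^n\kappa_1\le1.
\end{equation}
For a dyadic cube $Q$, let $t(Q)$ be the least $s\ge0$ for which some rigid motion $g$ satisfies
\[
|\{x\in Q^*:|u(x)-g(x)|>s\}|\le\kappa|Q|.
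\]
The minimum exists by (F1) and Fatou's lemma. We fix an optimal rigid motion $a_Q$ and set $\tau(Q):=\min\{1,t(Q)\}$.
\end{definition}

Our standing assumption is
\begin{equation}\label{e:H}
\int_{\R^n}d(x,x+h)\di x\le M|h|\qquad\text{for every }h\in\R^n.
\end{equation}

\begin{remark}\label{r:H}
If $u$ and $M$ are as in Theorem~\ref{t:korn}, a Borel representative of $u$, extended by zero, satisfies~\eqref{e:H}. Indeed, let $h=r\xi$ with $\xi\in\Sn$. For almost every segment $[x,x+h]\subset V$, the value $d(x,x+h)$ is at most the one-dimensional measure appearing in the definition of $GBD$, evaluated on that segment. By Fubini's theorem these segments contribute at most $r\hat\mu_u(V)$. The points $x$ for which the segment meets $\partial V$ have measure at most
\[
r\int_{\xi^\perp}\mathcal H^0((\partial V)^\xi_y)\di\HH(y)\le r\HH(\partial V).
\]
The remaining segments contribute nothing.
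\end{remark}

If $I^\pm$ are the halves of $I$, a change of variables gives $\int F\di\nu=\int(F(I^-)+F(I^+))\di\nu(I)$ for measurable $F\ge0$. By iteration,
\begin{equation}\label{e:unfold}
\int_{\{|J|<2r\}}F(J)\di\nu(J)=\int_{\cI_r}\sum_{J\preceq I}F(J)\di\nu(I).
\end{equation}

\begin{lemma}\label{l:seg}
We have $\int\Delta\di\nu\le CM$. Moreover, let $\cA$ be a set of segments such that $J\in\cA$ and $J\preceq J'$ imply $J'\in\cA$. For $I=[z,z']$ put
\[
\Gamma_\cA(I):=\sum_{J\preceq I,\ J\in\cA}\Delta(J).
\]
\begin{enumerate}[\rm(a)]
\item If $J_i\in\cA$, $J_i\preceq I$, and $\sum_i\chi_{J_i}\le N$ a.e.\ on $I$, then $\sum_id(J_i)\le N(d(I)+\Gamma_\cA(I))$.
\item If $x$ is an endpoint of some $J\in\cA$ with $J\preceq I$, then $\Delta(z,x,z')\le\Gamma_\cA(I)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By~\eqref{e:H}, $\int_{\cI_r}d\di\nu\le CM$ for every $r$. Also
\[
\int_{\cI_r}\Delta\di\nu=\int_{\cI_{r/2}}d\di\nu-\int_{\cI_r}d\di\nu.
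\]
Summing over $r\in2^{\mathbb Z}$ proves the first claim.

For (a) we may assume that the family is finite. Any two of its members are nested or non-overlapping. Removing the maximal ones repeatedly, we reduce to $N=1$. Now bisect every $J\preceq I$ that strictly contains some $J_i$. This gives a subdivision of $I$ that includes all the $J_i$. Each bisection raises the sum of $d$ over the subdivision by $\Delta(J)$, with $J\in\cA$. So the final sum is at most $d(I)+\Gamma_\cA(I)$, which proves (a). For (b), use this subdivision for the single segment $J$ and apply the triangle inequality.
\end{proof}

The next lemma is a Korn--Poincar\'e inequality in which a small set of directions may be ignored.

\begin{lemma}\label{l:korn}
There is $c_0=c_0(n)\in(0,1)$ with the following property. Let $Q$ be a dyadic cube and let $\Sigma\subseteq\Sn$ satisfy $\omega(\Sigma)\ge1-c_0$. Let $W(Q,\Sigma)$ be the set of segments $J\subset Q^*$ with $|J|\ge c_0\ell(Q)$ and direction in $\Sigma$. Then
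\[
\tau(Q)\ell(Q)^{n-1}\le C\int_{W(Q,\Sigma)}d\di\nu.
\]
\end{lemma}

\begin{proof}
Rescale the space variable so that $Q^*$ is a unit cube, and view $W=W(Q,\Sigma)$ as a subset of $Q^*\times Q^*$. Let $\theta=\theta(n)>0$ be chosen below. If $c_0$ is small in terms of $\theta$, the complement of $W$ has measure at most $\theta/2$. Put $s:=\frac2\theta\iint_Wd(x,y)\di x\di y$. It suffices to prove $\tau(Q)\le Cs$, so we may assume $s<1$. By Chebyshev's inequality, the symmetric set
\[
\mathcal N:=\{(x,y)\in Q^*\times Q^*:d(x,y)>s\}
\]
has measure at most $\theta$. Outside $\mathcal N$ we have $|(u(x)-u(y))\cdot(x-y)|\le Cs$.

Fix balls $B^0,\dots,B^n\subset Q^*$ such that any points $z_i\in B^i$ span a simplex of volume at least $c$. Choose the $z_i$ independently and uniformly. The probability that some $(z_i,z_j)$ lies in $\mathcal N$ is at most $C\theta$. The expected measure of $F:=\{x:(x,z_i)\in\mathcal N\text{ for some }i\}$ is also at most $C\theta$. For small $\theta$ we can therefore fix the $z_i$ so that no pair lies in $\mathcal N$ and $|F|\le\kappa|Q|$.

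By polarization, the affine map agreeing with $u$ at the $z_i$ has symmetric gradient of norm at most $Cs$. Hence $|u(z_i)-g(z_i)|\le Cs$ for all $i$ and some rigid motion $g$. For $x\in Q^*\setminus F$ we get $|(u-g)(x)\cdot(x-z_i)|\le Cs$ for all $i$. Subtracting, $|(u-g)(x)\cdot(z_i-z_0)|\le Cs$, and so $|(u-g)(x)|\le Cs$.
\end{proof}

Given $\eta>0$ and a dyadic cube $Q$, define
\[
\gamma(Q):=\int_{\{I\,:\,I\cap13Q\ne\emptyset,\ \eta\ell(Q)\le|I|<4\ell(Q)\}}\Delta\di\nu.
\]

\begin{lemma}\label{l:list}
There are $\eta\in(0,c_0/2]$ and an integer $m\ge2^n$, depending only on $n$, with the following property. If $\gamma(R)\le\ell(R)^{n-1}$, then some nonempty set $\cG$ of at most $m$ rigid motions satisfies
\begin{equation}\label{e:list}
\big|\{x\in R^*:\min_{g\in\cG}|u(x)-g(x)|>1\}\big|\le\kappa_1|R|.
\end{equation}
\end{lemma}

\begin{proof}
Write $\ell=\ell(R)$. Divide $R^*$ into dyadic cubes $P$ of side $2^{-j}\ell$, with $j\ge1$ so large that $\diam P^*<\ell$, and let $\eta:=c_02^{-j}$. The cubes $P^*$ lie in $13R$ and have bounded overlap. Let $\cA$ consist of the segments of length at least $\eta\ell$ that meet $13R$. Lemma~\ref{l:korn} with $\Sigma=\Sn$, formula~\eqref{e:unfold} and Lemma~\ref{l:seg}(a) give
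\[
\sum_P\tau(P)\ell(P)^{n-1}\le C\int_{\cI_\ell\cap\cA}(1+\Gamma_\cA)\di\nu\le C(\ell^{n-1}+\gamma(R))\le C\ell^{n-1},
\]
with $C$ independent of $j$. So the cubes with $\tau(P)=1$ have total volume at most $C2^{-j}|R|$. Fix $j=j(n)$ so that this is at most $\kappa|R|$. In every other cube, $|u-a_P|\le1$ outside a set of measure $\kappa|P|$. Thus $\cG:=\{a_P\}_P$ satisfies~\eqref{e:list}.
\end{proof}

From now on $\eta$ and $m$ are fixed. Each segment is counted in $\gamma(Q)$ for at most $C$ dyadic cubes $Q$, so Lemma~\ref{l:seg} gives
\begin{equation}\label{e:carleson}
\sum_{Q\text{ dyadic}}\gamma(Q)\le CM.
\end{equation}
The following lemma is the core of the proof.

\begin{lemma}\label{l:step}
For every dyadic cube $R$ there are a nonempty set $\cG_R$ of at most $m$ rigid motions, equal to $\{a_R\}$ if $\tau(R)<1$, and a family $\ch(R)$ of disjoint proper dyadic subcubes, called the children of $R$, such that:
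\begin{enumerate}[\rm(i)]
\item $\min_{g\in\cG_R}|u-g|\le C\tau(R)$ a.e.\ in $R$ outside the children;
\item for every child $Q$ with $\tau(Q)<1$ there is $g\in\cG_R$ with $\sup_Q|a_Q-g|\le C(\tau(R)+\tau(Q))$;
\item $\sum_{Q\in\ch(R)}|Q|\le\frac12|R|+\ell(R)\gamma(R)$;
\item if $\cT(R)$ is the set of dyadic cubes $P\subseteq R$ contained in no child, then
\[
\sum_{Q\in\ch(R)}\tau(Q)\ell(Q)^{n-1}\le C\sum_{P\in\cT(R)}\gamma(P).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\ell=\ell(R)$ and $\tau=\tau(R)$. Suppose first that $\tau=1$ and $\gamma(R)>\ell^{n-1}$. Take as children the $2^n$ dyadic subcubes $Q$ of side $\ell/2$, and let $\cG_R:=\{a_Q\}_Q$. Then (i)--(iv) are immediate.

In the other cases let $\cG_R:=\{a_R\}$ if $\tau<1$, and take $\cG_R$ from Lemma~\ref{l:list} if $\tau=1$. Put
\[
\rho(x):=\min_{g\in\cG_R}|u(x)-g(x)|,\qquad\rho_\xi(x):=\min_{g\in\cG_R}|(u(x)-g(x))\cdot\xi|\le\rho(x).
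\]
By the choice of $\cG_R$ and by (F3),
\begin{equation}\label{e:rho}
|R^*\cap\{\rho>\tau\}|\le\kappa_1|R|,\qquad\omega(\{\xi:\rho_\xi(x)<\beta\rho(x)\})\le C\beta\quad(\beta>0).
\end{equation}

\emph{Step 1: large values of $\rho$ produce a defect.} Let $z,x,z'$ lie on a line of direction $\xi$, and let $s\ge\tau$. We claim that
\begin{equation}\label{e:bump}
\rho_\xi(x)\ge s+\max\{\rho_\xi(z),\rho_\xi(z')\}\quad\Longrightarrow\quad\Delta(z,x,z')\ge\min\{1,s\}.
\end{equation}
Along the line, the increments of $\rho_\xi$ are bounded by those of $u\cdot\xi$. If $\tau=1$, this gives $d(z,x)=d(x,z')=1$, and the claim follows. If $\tau<1$, then $\rho_\xi=|f|$ with $f=(u-a_R)\cdot\xi$. The value $f(x)$ is at distance at least $s$ from the interval with endpoints $f(z)$ and $f(z')$. For $s>0$, one of $d(z,x)$, $d(x,z')$ is therefore at least $d(z,z')$, and the other is at least $\min\{1,s\}$. The case $s=0$ is trivial.

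Fix $\beta=\beta(n)\in(0,1)$ such that the last bound in~\eqref{e:rho} is at most $1/4$. Set
\[
K_0:=2/\beta,\qquad E_0:=7R\cap\{\rho>K_0\tau\},\qquad\phi:=\min\{1,\rho\}\chi_{E_0}.
\]
Let $x\in E_0$. If $\ell\le|h|<2\ell$, then $x\pm h\in R^*$. By~\eqref{e:kappa} and~\eqref{e:rho}, at least half of these $h$ satisfy $\rho(x\pm h)\le\tau$ and $\rho_{h/|h|}(x)\ge\beta\rho(x)$. For them, \eqref{e:bump} with $s=\beta\rho(x)/2$ gives $\Delta(x-h,x,x+h)\ge c\phi(x)$. Integrating in $h$ and $x$, we obtain
\begin{equation}\label{e:phi}
\int\phi\di x\le C\ell\gamma(R).
\end{equation}
We also have
\begin{equation}\label{e:dtop}
d(z,z')\le2K_0\tau+\phi(z)+\phi(z')\qquad\text{for }z,z'\in7R.
\end{equation}
This is trivial if $\tau=1$. If $\tau<1$, it follows from $d(z,z')\le\min\{1,\rho(z)+\rho(z')\}$.

\emph{Step 2: the children.} Let $K=K(n)\ge K_0+1$ be chosen in Step~3, and put $E:=R\cap\{\rho>K\tau\}$. Then $|E|\le\kappa_1|R|$. Call a dyadic cube $P\subseteq R$ \emph{dense} if $|E\cap P|\ge2^{-n-1}|P|$. By~\eqref{e:kappa}, a dense cube satisfies $\diam(13P)<\ell$, and hence $13P\subset3R$. We define the children as the maximal dyadic cubes $Q\subseteq R$ such that
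\[
13Q\subseteq13P\quad\text{for some dense cube }P.
\]

Every dense cube lies in a child. By Lebesgue's theorem the children cover almost all of $E$, which proves (i). They are covered by the cubes $13P$ with $P$ maximal dense, so their total volume is at most $13^n2^{n+1}|E|\le|R|/2$. This proves (iii).

The dyadic parent of a child $Q$ is not dense, so $|E\cap Q|\le|Q|/2$. If $\tau(Q)<1$, then $|u-a_Q|\le\tau(Q)$ on at least three quarters of $Q$. Hence, for some $g\in\cG_R$, we have $|a_Q-g|\le\tau(Q)+K\tau$ on a subset of $Q$ of measure at least $|Q|/(4m)$. Now (F1) gives (ii).

For (iv) we need two more properties. First, \emph{the cubes $Q^*$, $Q\in\ch(R)$, have bounded overlap}. Indeed, suppose that $Q_1^*$ meets $Q_2^*$ and $\ell(Q_2)\le\ell(Q_1)/32$. Let $\hat Q_2$ be the dyadic parent of $Q_2$. Then $13\hat Q_2$ meets $11Q_1$ and has side less than $\ell(Q_1)$. So it lies in $13Q_1$, against the maximality of $Q_2$. Thus intersecting cubes $Q^*$ have comparable sides, and the claim follows.

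Second, \emph{for every child $Q$ there is a dense child $P(Q)$ with $13Q\subseteq13P(Q)$}. Take a largest dense cube $P$ with $13Q\subseteq13P$. It lies in a child $Q'$, and $13P\subseteq13Q'\subseteq13P'$ for some dense $P'$. The choice of $P$ gives $\ell(P')\le\ell(P)$, so $P=Q'$.

\emph{Step 3: reduction to long segments.} Set $E^\xi:=E\cap\{\rho_\xi\ge(K_0+1)\tau\}$. For a dense child $P$ let
\[
\Sigma_P:=\{\xi\in\Sn:|E^\xi\cap P|\ge\tfrac12|E\cap P|\}.
\]
By~\eqref{e:rho}, every $x\in E$ satisfies $\omega(\{\xi:x\notin E^\xi\})\le C(K_0+1)/K$. By Fubini's theorem and Chebyshev's inequality, we can fix $K=K(n)$ so that $\omega(\Sigma_P)\ge1-c_0$ for all such $P$.

Let $\cA$ be the set of segments $J$ such that $J\cap13Q\neq\emptyset$ and $|J|\ge c_0\ell(Q)$ for some child $Q$. For such $J$ and $Q$, with $|J|<2\ell$, take the smallest dyadic cube $P$ with $Q\subsetneq P\subseteq R$ and $|J|<2\ell(P)$. Then $P\in\cT(R)$, the segment $J$ meets $13P$, and $|J|\ge c_0\ell(P)/2\ge\eta\ell(P)$. So $J$ is counted in $\gamma(P)$. For $I=[z,z']$ put
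\[
\Psi(I):=\Gamma_\cA(I)+\phi(z)+\phi(z').
\]
Since $R\in\cT(R)$, formulas~\eqref{e:unfold} and~\eqref{e:phi} give
\begin{equation}\label{e:Psi}
\int_{\cI_\ell}\Psi\di\nu\le C\sum_{P\in\cT(R)}\gamma(P).
\end{equation}

Let $Y$ be the set of $I\in\cI_\ell$ for which there is a dense child $P$ such that $I$ meets $13P$ and has direction in $\Sigma_P$. These segments lie in $7R$. For each child $Q$ put $W_Q:=W(Q,\Sigma_{P(Q)})\subset\cA$.

Fix $I\in\cI_\ell$ and consider the pairs $(Q,J)$ with $J\in W_Q$ and $J\preceq I$. There are none unless $I\in Y$. Moreover, each point of $I$ lies in $J$ for at most $C$ pairs, because the cubes $Q^*$ have bounded overlap and $|J|$ is comparable to $\ell(Q)$. Lemma~\ref{l:korn}, \eqref{e:unfold}, Lemma~\ref{l:seg}(a) and~\eqref{e:dtop} now yield
\begin{equation}\label{e:reduction}
\sum_{Q\in\ch(R)}\tau(Q)\ell(Q)^{n-1}\le C\int_Y(d+\Gamma_\cA)\di\nu\le C\tau\nu(Y)+C\int_{\cI_\ell}\Psi\di\nu.
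\end{equation}

\emph{Step 4: the measure of $Y$.} Fix $h$ with $\ell\le|h|<2\ell$. Let $\xi:=h/|h|$ and $Y_h:=\{z:[z,z+h]\in Y\}\subseteq7R$. The projection $\pi_\xi(Y_h)$ is covered by the sets $\pi_\xi(13P)$, where $P$ ranges over the dense children with $\xi\in\Sigma_P$. Vitali's covering lemma in $\xi^\perp$ selects among them cubes $P_i$ with pairwise disjoint projections such that
\[
|Y_h|\le C\ell\sum_i\ell(P_i)^{n-1}.
\]
Choose integers $k_i\ge0$ with $\diam P_i<2^{-k_i}|h|\le2\diam P_i$. The sets
\[
(E^\xi\cap P_i)-j2^{-k_i}h,\qquad0\le j<2^{k_i},
\]
are pairwise disjoint as $i$ and $j$ vary. Since $|E^\xi\cap P_i|\ge2^{-n-2}|P_i|$, their union $Y'_h$ satisfies
\[
|Y'_h|\ge c\ell\sum_i\ell(P_i)^{n-1}\ge c|Y_h|.
\]

Let $z\in Y'_h$ and $I=[z,z']$, where $z'=z+h$. Then $z,z'\in7R$. By construction, some $x\in E^\xi\cap P_i$ is an endpoint of a segment $J\preceq I$ of length $2^{-k_i}|h|$, and $J\in\cA$ because $P_i$ is a child. If $z$ or $z'$ belongs to $E_0$, then $\phi(z)+\phi(z')\ge\tau$. Otherwise $\rho_\xi(z),\rho_\xi(z')\le K_0\tau$, and Lemma~\ref{l:seg}(b) together with~\eqref{e:bump} gives
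\[
\Gamma_\cA(I)\ge\Delta(z,x,z')\ge\tau.
\]
In both cases $\Psi(I)\ge\tau$. Therefore $\tau|Y_h|\le C\int\Psi([z,z+h])\di z$. Integrating against $|h|^{-n-1}\di h$, we find $\tau\nu(Y)\le C\int_{\cI_\ell}\Psi\di\nu$. With~\eqref{e:Psi} and~\eqref{e:reduction}, this proves (iv).
\end{proof}

We now iterate Lemma~\ref{l:step} and keep only some of the resulting cubes.

\begin{lemma}\label{l:cells}
There are $C_0=C_0(n)\ge1$ and, after a translation of $u$, a family $\cF$ of dyadic cubes with $\sum_{R\in\cF}\ell(R)^{n-1}\le CM$ whose cells satisfy
\[
\min_{g\in\cG_R}|u-g|\le C_0\ \text{ a.e.\ in }D_R\quad(R\in\cF),\qquad|u|\le C_0\ \text{ a.e.\ in }D_\infty.
\]
\end{lemma}

\begin{proof}
After a translation, the support of $u$ lies in a dyadic cube $R_0$ and has measure at most $\kappa|R_0|$. Then $\tau(R_0)=0$ and $a_{R_0}=0$. Let $\cS$ consist of $R_0$, its children, their children, and so on. The families $\cT(R)$, $R\in\cS$, are pairwise disjoint. By (iv) and~\eqref{e:carleson},
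\begin{equation}\label{e:packing}
\sum_{R\in\cS}\tau(R)\ell(R)^{n-1}\le CM.
\end{equation}
Summing (iii) generation by generation gives $\sum_{R\in\cS}|R|<\infty$. So for a.e.\ $x\in R_0$ the cubes of $\cS$ containing $x$ form a finite chain $R_0\supset\dots\supset R_k$. By (i) and (ii),
\begin{equation}\label{e:chain}
\min_{g\in\cG_{R_i}}|u(x)-g(x)|\le C\sum_{j=i}^k\tau(R_j)\qquad\text{if }\tau(R_j)<1\text{ for all }j>i.
\end{equation}

For $R\in\cS$ let $s(R)$ be the sum of $\tau(R')$ over all $R'\in\cS$ with $R'\supseteq R$. Given $\vartheta\in[0,1)$, let $\cF$ consist of those $R\in\cS$ for which the interval $(s(R)-\tau(R),s(R)]$ meets $\vartheta+\mathbb Z$. For uniformly distributed $\vartheta$ this has probability $\tau(R)$. By~\eqref{e:packing}, some $\vartheta$ gives $\sum_{R\in\cF}\ell(R)^{n-1}\le CM$.

In the chain of $x$, let $R_i$ be the last cube in $\cF$, or let $i=0$ if there is none. The interval $(s(R_i),s(R_k)]$ misses $\vartheta+\mathbb Z$, so $\sum_{j>i}\tau(R_j)<1$. We conclude by~\eqref{e:chain}.
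\end{proof}

Next we divide each cell according to the rigid motion that approximates $u$.

\begin{lemma}\label{l:partition}
There are a Caccioppoli partition $\cP_0$ and a piecewise rigid motion $a_0=\sum_{E\in\cP_0}g_E\chi_E$ such that
\[
\HH(\partial^*\cP_0)\le CM,\qquad\|u-a_0\|_\infty\le C_1=C_1(n).
\]
One element of $\cP_0$ is $D_\infty$, with $g_{D_\infty}=0$. Every other element $E$ lies in some $D_R$ and has $g_E\in\cG_R$.
\end{lemma}

\begin{proof}
There are $\alpha\in(0,1)$ and a finite set $\Xi\subset\Sn$, depending only on $n$, with this property: given at most $m^2$ vectors, $\Xi$ contains an orthonormal basis such that $|v\cdot\xi|\ge2\alpha|v|$ for each given vector $v$ and each $\xi$ in the basis. Indeed, by (F3), for small $\alpha$ a random basis satisfies these inequalities with $3\alpha$ with positive probability. It then suffices to take a finite $\alpha$-net in $O(n)$.

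Fix $R\in\cF$. Let $Z$ be the union of the subspaces $Z_b$ of (F2), over the nonconstant differences $b$ of elements of $\cG_R$. Divide $R\setminus Z$ into the maximal dyadic cubes $P\subseteq R$ with $\diam P\le\alpha\dist(P,Z)$. Any such $P\ne R$ is within distance $C\ell(P)$ of $Z$. So at most $C2^{k(n-2)}$ of them have side $2^{-k}\ell(R)$, and
\begin{equation}\label{e:whitney}
\sum_P\Per(D_R\cap P)\le\Per(D_R)+\sum_P\Per(P)\le\Per(D_R)+C\ell(R)^{n-1}.
\end{equation}

Fix $P$, with center $x_P$, and let $D:=D_R\cap P$. By (F2), every difference $b$ of elements of $\cG_R$ satisfies $|b-b(x_P)|\le\alpha|b(x_P)|$ on $P$. Choose a basis in $\Xi$ for the vectors $b(x_P)$. For $\xi$ in this basis,
\[
\alpha|b(x_P)|\le|b\cdot\xi|\le|b|\le2|b(x_P)|\qquad\text{on }P.
\]
Start with the set $\cG_R$ and with $r=C_0$. As long as two distinct members satisfy $\alpha|(g-g')(x_P)|<3r$, delete one of them and replace $r$ by $(1+6/\alpha)r$. The process stops with $1\le r\le C_1(n)$. Almost everywhere in $D$, $u$ is within $r$ of a surviving member, and distinct survivors satisfy $|(g-g')\cdot\xi|\ge3r$ on $P$ for all $\xi$ in the basis.

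Hence the sets $E:=D\cap\{|u-g|\le r\}$, with $g$ a survivor, partition $D$. We put $g_E:=g$. If $x$ and $x+s\xi$ lie in two different such sets, then $|(u(x+s\xi)-u(x))\cdot\xi|\ge3r-2r\ge1$. Thus, for a.e.\ $x$,
\[
|\chi_E(x+s\xi)-\chi_E(x)|\le|\chi_D(x+s\xi)-\chi_D(x)|+\chi_D(x)\,d(x,x+s\xi).
\]
Integrating, dividing by $s$ and summing over the basis, we get
\[
\Per(E)\le n\Per(D)+\liminf_{s\downarrow0}\frac1s\sum_{\xi\in\Xi}\int_Dd(x,x+s\xi)\di x.
\]
The sets $D$ are pairwise disjoint, and each contains at most $m$ sets $E$. Fatou's lemma, \eqref{e:H} and~\eqref{e:whitney} give $\sum_E\Per(E)\le CM$.
\end{proof}

\begin{remark}\label{r:BD}
Let $a$ be a piecewise rigid motion subordinate to $\cP$, and suppose that $v:=u-a$ is bounded and has bounded support. For a.e.\ $x$ such that $x$ and $x+s\xi$ lie in the same element,
\[
|(v(x+s\xi)-v(x))\cdot\xi|\le(1+2\|v\|_\infty)\,d(x,x+s\xi).
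\]
The other points $x$ have measure at most $s\sum_{E\in\cP}\Per(E)$. By~\eqref{e:H}, this bounds the total variation of $D_\xi(v\cdot\xi)$ for every $\xi\in\Sn$. By polarization, $v\in BD(\R^n)$ and
\[
|\E v|(\R^n)\le C(1+\|v\|_\infty)\big(M+\HH(\partial^*\cP)\big).
\]
\end{remark}

It remains to remove most of the interfaces across which $u$ does not have a large jump.

\begin{proof}[Proof of Theorem~\ref{t:korn}]
Extend $u$ by zero. By Remark~\ref{r:H} the lemmas apply; let $\cF$, $\cP_0$, $a_0$ be as above. We shall choose a power of two $N$, an integer $L$ and a number $T\ge1$, in this order.

\emph{Step 1: a shifted grid.} Translate the dyadic grid by a vector $y$, and let $G_r$ be the union of the boundaries of the translated cubes of side $r$. Put
\[
X_1:=\bigcup_{R\in\cF}\big(\overline R\cap G_{N\ell(R)}\big).
\]
If $y$ is uniformly distributed in $[0,N\ell(R_0))^n$, the mean of $\HH(X_1)$ is at most $\frac nN\sum_{R\in\cF}\ell(R)^{n-1}$. Also, for a.e.\ $y$, the set $G:=\bigcup_rG_r$ satisfies $\HH(G\cap\partial^*\cP_0)=0$. Fix $N=N(n,\varepsilon)$ and $y$ so that this holds and $\HH(X_1)\le\varepsilon M/3$.

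Let $\cF'$ be the family of translated cubes $S$ that meet some $R\in\cF$ with $\ell(S)=N\ell(R)$. Then $\sum_{S\in\cF'}\ell(S)^{n-1}\le CN^{n-1}M$. Denote the cells of $\cF'$ by $D'_S$ and $D'_\infty$, and note that $D'_\infty\subseteq D_\infty$. For $S\in\cF'$ let
\[
\cG'_S:=\bigcup\{\cG_R:R\in\cF,\ N\ell(R)\ge\ell(S),\ D_R\cap S\ne\emptyset\}.
\]
The cube $S$ is covered by $(N+1)^n$ dyadic cubes of side $\ell(S)/N$, and each of them meets at most one cell $D_R$ with $N\ell(R)\ge\ell(S)$. Hence $\#\cG'_S\le m(N+1)^n$. Fix an ordering of each $\cG'_S$.

The \emph{depth} of $S\in\cF'$ is the number of cubes of $\cF'$ strictly containing it. For $L=L(n,\varepsilon)$ large, there is a residue class modulo $L$ such that the cubes with depth in this class have total perimeter at most $\varepsilon M/3$. Call them \emph{cut cubes}, and let $X_2$ be the union of their boundaries.

\emph{Step 2: definition of $a$.} For $S\in\cF'$ let $S_1$ be the smallest cut cube containing $S$. If there is none, let $S_1$ be the largest cube of $\cF'$ containing $S$. Let $S_1\supset\dots\supset S_k=S$ be all the cubes of $\cF'$ between these two, so that $k\le L$. Form the ordered list
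\[
\cL_S:=(0,\cG'_{S_1},\dots,\cG'_{S_k}),\qquad\text{and set }\cL_\infty:=(0).
\]
The length of these lists is bounded in terms of $n$ and $\varepsilon$.

Let $x\in E\cap D'_S$ with $E\in\cP_0$. Then $g_E$ occurs in $\cL_S$. This is clear if $E=D_\infty$. If $E\subseteq D_R$, the translated cube of side $N\ell(R)$ containing $x$ belongs to $\cF'$, so $\ell(S)\le N\ell(R)$ and $g_E\in\cG'_S$. We \emph{select} at $x$ the first $g\in\cL_S$ with $|g_E(x)-g(x)|\le T$, and we set $a(x):=g(x)$. Then $a=0$ in $D_\infty$ and
\begin{equation}\label{e:sup}
\|u-a\|_\infty\le C_1+T.
\end{equation}

Subdivide each cell $D'_S$ by the convex sets $S\cap\{|g-g'|\le T\}$, where $g,g'\in\cL_S$. Their number is bounded, and each has perimeter at most $\Per(S)$. So this gives a Caccioppoli partition. Let $\cP_1$ be its common refinement with $\cP_0$. The selected rigid motion is the same throughout each element of $\cP_1$. Joining the elements with the same selection, we obtain a Caccioppoli partition $\cP$ to which $a$ is subordinate.

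\emph{Step 3: choice of $T$.} Let $\Lambda:=\{x\in\partial^*\cP_0:|[a_0](x)|>\sigma+2C_1\}$. By Remark~\ref{r:BD}, $u-a_0\in BD(\R^n)$. Its one-sided limits on $\partial^*\cP_0$ are bounded by $C_1$, so $\Lambda\subseteq J^\sigma_u$ up to an $\HH$-null set. Let $X(T)$ be the union over $S\in\cF'$ of
\begin{enumerate}[(a)]
\item the sets $\overline S\cap\{|g-g'|=T\}$, with $g,g'\in\cL_S$;
\item the points $x\in(D'_S\cap\partial^*\cP_0)\setminus\Lambda$ such that, for some $g\in\cL_S$, the number $T$ lies in the closed interval with endpoints $|a_0^\pm(x)-g(x)|$.
\end{enumerate}
If $b=g-g'$ is not constant, the coarea formula and (F2) give
\[
\int_1^\infty\HH(\overline S\cap\{|b|=T\})\frac{\mathrm dT}T\le\int_S\frac{\mathrm dx}{\dist(x,Z_b)}\le C\ell(S)^{n-1}.
\]
A constant $b$ matters for at most one value of $T$. In (b), for given $x$ and $g$, the values of $T$ form an interval of length at most $\sigma+2C_1$. Therefore
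\[
\int_1^\infty\HH(X(T))\frac{\mathrm dT}T\le C'M,\qquad C'=C'(n,\varepsilon,\sigma).
\]
We fix $T\in[1,e^{3C'/\varepsilon}]$ with $\HH(X(T))\le\varepsilon M/3$.

\emph{Step 4: the interfaces.} We claim that, up to an $\HH$-null set,
\begin{equation}\label{e:incl}
\partial^*\cP\subseteq\Lambda\cup X_1\cup X_2\cup X(T).
\end{equation}
Indeed, $\HH$-a.e.\ $x\in\partial^*\cP$ lies in the reduced boundary of two elements $F^\pm\subseteq E^\pm\cap D'_{S^\pm}$ of $\cP_1$ with different selections, where $E^\pm\in\cP_0$. Assume $x\notin X_1\cup X_2$.

Suppose first that $x\notin G$. Then $x$ is interior to every translated cube whose closure contains it. Hence $S^+=S^-=:S$ and $x\in D'_S$. Since the selections differ, $S\ne\infty$. Let $g$ be the earlier of the two selections in $\cL_S$, say that of $F^+$. By continuity,
\[
|g_{E^+}(x)-g(x)|\le T\le|g_{E^-}(x)-g(x)|.
\]
If $E^+=E^-$, then $x$ lies in a set of type (a). Otherwise, apart from a null set, $x$ lies in $\Lambda$ or is of type (b).

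Suppose now that $x\in G$. Since $\HH(G\cap\partial^*\cP_0)=0$, we may assume $E^+=E^-=:E$. The selection on $D_\infty$ is always $0$, so $E\subseteq D_R$ for some $R\in\cF$, and $x\in\overline R$. Let $\mathcal C\subseteq\cF'$ consist of the cut cubes and the cubes of side at least $N\ell(R)$. As $x\notin X_1\cup X_2$, the point $x$ is on the boundary of no cube of $\mathcal C$. If such a cube contains $S^+$, it has $x$ in its interior. It then meets $D'_{S^-}$, and so contains $S^-$. By symmetry, $S^+$ and $S^-$ are contained in the same cubes of $\mathcal C$.

One of these is the translated cube $\hat S\ni x$ of side $N\ell(R)$. It follows that the chains defining $\cL_{S^+}$ and $\cL_{S^-}$ start at the same cube $S_1$, and agree down to the smaller of $S_1$ and $\hat S$. Call this cube $\tilde S$. Since $g_E\in\cG'_{\tilde S}$, both selections occur in the common initial part of the two lists. The earlier one, $g$, satisfies $|g_E-g|\le T$ on one of $F^\pm$ and $|g_E-g|>T$ on the other. Hence $x$ lies in a set of type (a). This proves~\eqref{e:incl}.

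The two estimates on $\partial^*\cP$ follow from~\eqref{e:incl} and Lemma~\ref{l:partition}. The estimates on $u-a$ follow from~\eqref{e:sup} and Remark~\ref{r:BD}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:comp}]
Let $M:=1+\sup_k\hat\mu_{u_k}(U)+\HH(\partial V)$. Apply Theorem~\ref{t:korn} to $u_k|_V$, with $\min\{1,\varepsilon/M\}$ in place of $\varepsilon$. This gives~\eqref{e:bounds} and~\eqref{e:sharp}. By the compact embedding of $BD$, a subsequence of $u_k-a_k$ converges in $L^1_{\rm loc}(V;\R^n)$. The bounds~\eqref{e:bounds} then give the stated convergence.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:fine}]
For (a), apply Theorem~\ref{t:korn} with $\varepsilon=\sigma=1$ to $\lambda u$, with $\lambda$ large, and divide by $\lambda$. Statements (b) and (c) are local, so we may assume that $U$ is a ball. Then (b) follows from (a), since both $v$ and $a$ are approximately differentiable a.e.

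For (c), use (a) to find piecewise rigid motions $a_j\to u$ in $L^\infty(U)$. Let $\mathcal J$ be the class of functions on $B_1$ that are constant on each side of some hyperplane through the origin. It is closed under uniform convergence. For $\HH$-a.e.\ $x$ and every $j$, the structure of Caccioppoli partitions shows that $a_j(x+r\,\cdot)$ converges in measure, as $r\to0$, to an element of $\mathcal J$. These elements form a Cauchy sequence in $L^\infty$. So $u(x+r\,\cdot)$ also converges in measure to an element of $\mathcal J$, which is constant unless $x\in J_u$.

If $u\in BD(U)$, then $|\E u|(B_r(x))=O(r^{n-1})$ for $\HH$-a.e.\ $x$, as for any finite measure. At such points there are rigid motions $g_r$ for which $u(x+r\,\cdot)-g_r$ is bounded in $L^{n/(n-1)}(B_1)$. Convergence in measure and (F1) show that the $g_r$ stay bounded. Hence the convergence holds in $L^1(B_1)$, which proves (c).

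To prove~\eqref{e:trace} we may assume $\|v\|_\infty<1$, by homogeneity. Then~\eqref{e:H} holds for $v$ with $M=\int|e(v)|\di x$, and $\tau(Q)<1$ for all $Q$. By~\eqref{e:chain} with $i=0$,
\[
|v|\le C\sum_{R\in\cS}\tau(R)\chi_R\qquad\text{a.e.\ in }\R^n.
\]
By Fubini's theorem and~\eqref{e:packing}, $\int|v(x+z)|\di\mu(x)\le CM$ for a.e.\ $z$. Let $z\to0$.
\end{proof}

\begin{remark}\label{r:optimal}
Theorem~\ref{t:comp} fails for $\varepsilon=0$: take $U=V$ a ball and $u_k$ equal to a fixed unbounded $W^{1,1}$ function.

The partitions cannot be independent of $k$. Take $u_k=ke_1\chi_{\{x_1<1/k\}}$ in $U=(0,1)^n$. For a fixed $\cP$, only finitely many of the sets $U\cap\{x_1=1/k\}$ can lie in $\partial^*\cP$ up to $\HH$-null sets. For all other $k$ we have $\|u_k-a_k\|_\infty\ge k/2$.

Finally, the condition on $\partial V$ cannot be omitted. Let $h_i=4^{-i}$, $U_i=(0,1)\times(h_i,2h_i)$ and $U=\bigcup_{i\ge1}U_i\subset\R^2$. Set
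\[
u(x):=(ih_i)^{-2}\big(-2x_1(x_2-h_i),\,x_1^2\big)\qquad\text{in }U_i.
\]
Then $\int_{U_i}|e(u)|\di x=i^{-2}$, so $u\in GBD(U)$. Suppose that $|u-a|\le H$ a.e.\ in $U$, with $a$ subordinate to $\cP$. The second component of $u$ shows that each element of $\cP$ meets almost every horizontal section of $U_i$ in length at most $4\sqrt H\,ih_i$. By slicing, $\mathcal H^1(U_i\cap\partial^*\cP)\ge(4\sqrt H\,i)^{-1}-h_i$, which is not summable.
\end{remark}

\begin{remark}\label{r:recover}
Let us recover the convergence statements of~\cite{AT,CC2} and~\eqref{e:CC}. By the compactness of Caccioppoli partitions~\cite[Theorem~4.19]{AFP}, along a subsequence the elements of $\cP_k$, suitably numbered, converge in measure to those of a partition of $V$. On each limit element, $u_k-g_k$ converges in measure for suitable rigid motions $g_k$.

Exhausting $U$ and diagonalizing, we cover almost all of $U$ by countably many sets, on the $i$-th of which $u_k-g^i_k$ converges a.e. We may assume that each sequence $g_k^i$ and $g^i_k-g^j_k$ either converges or tends to infinity in modulus a.e. Join the sets for which $g^i_k-g^j_k$ converges. This gives a partition $\mathcal Q$ of $U$, and $A$ is a union of its elements.

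By (F1), for any $V$, $\varepsilon$ and $\sigma$, every limit of the $\cP_k$ along a further subsequence refines $\mathcal Q$ in $V$. Hence~\eqref{e:sharp} and the lower semicontinuity of the perimeter give
\[
\HH(V\cap\partial^*\mathcal Q)\le\liminf_k\HH(J^\sigma_{u_k})+\varepsilon.
\]
This yields~\eqref{e:CC}, and the same bound for the perimeter of $A$ in $U$.
\end{remark}

\begin{remark}
Let $u\in GSBD(V)$ with $e(u)\not\equiv0$ and $H:=\HH(J_u)+\HH(\partial V)<\infty$. For $\lambda>0$ we have $\hat\mu_{\lambda u}(V)\le\lambda\|e(u)\|_{L^1}+\HH(J_u)$. Apply Theorem~\ref{t:korn} to $\lambda u$ with $\lambda=H/\|e(u)\|_{L^1}$. For every $\varepsilon\in(0,1]$ we obtain $\cP$ and $a$ such that
\[
\HH\big((V\cap\partial^*\cP)\setminus J_u\big)\le\varepsilon H,\qquad H\|u-a\|_{L^\infty(V)}+|\E(u-a)|(V)\le C_{n,\varepsilon}\|e(u)\|_{L^1(V)}.
\]
This extends the planar $L^\infty$ estimate of~\cite{F} to every dimension, with the $L^1$ norm of $e(u)$ in place of its $L^2$ norm.
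\end{remark}

\end{document}
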